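\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathsf A}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[The polynomial Szemer\'edi theorem with bounds]{A combinatorial proof of the multidimensional polynomial Szemer\'edi theorem, with explicit bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_1,\dots,P_k\colon\Z\to\Z^d$ be polynomial maps vanishing at $0$. Bergelson and Leibman proved by ergodic theory that, for large $N$, every subset of $\{1,\dots,N\}^d$ of density $\delta$ contains a configuration $x,x+P_1(n),\dots,x+P_k(n)$ with $n\ge1$. We give a finite combinatorial proof, and with it a bound on $N$ for every family of polynomials in every dimension. For a fixed family the bound is primitive recursive in $1/\delta$ when $d=1$, and each further dimension costs one diagonalization of Ackermann type. Apart from the Cauchy--Schwarz inequality and elementary algebra, the only input is the polynomial Hales--Jewett theorem.
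\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}\
\medskip

Write $[N]=\{1,\dots,N\}$. The \emph{density} of a subset $E$ of a finite set $S$ is $|E|/|S|$. Many results of Ramsey theory have a colouring form, which corresponds to topological recurrence, and a stronger density form, which corresponds to recurrence in measure preserving systems. For linear configurations the density form is the following extension of Szemer\'edi's theorem.

\medskip
\noindent{\bf Theorem} \emph{(Furstenberg--Katznelson)} \cite{FK78}
\emph{Let $v_1,\dots,v_k\in\Z^d$ and $\delta>0$. If $N$ is large, then every $E\subseteq[N]^d$ of density at least $\delta$ contains $x,x+nv_1,\dots,x+nv_k$ for some $x$ and some $n\ge1$.}
\medskip

The original proof gave no value of $N$. Finite proofs, with bounds of Ackermann type, came from hypergraph regularity \cite{Go07,NRS,RS} and from the Polymath proof of the density Hales--Jewett theorem \cite{Po}. The polynomial extension reads as follows.

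\medskip
\noindent{\bf Theorem} \emph{(Bergelson--Leibman)} \cite{BL96}
\emph{Let $P_1,\dots,P_k\in\Z^d[n]$ satisfy $P_i(0)=0$, and let $\delta>0$. If $N$ is large, then every $E\subseteq[N]^d$ of density at least $\delta$ contains}
\begin{equation}\label{config}
x,\ x+P_1(n),\ \dots,\ x+P_k(n)
\end{equation}
\emph{for some $x$ and some $n\ge1$.}
\medskip

The colouring form of this theorem underlies the results on mixing of all orders along polynomials in minimal systems, such as those of Huang, Shao and Ye \cite{HSY} and of Cao and Shao \cite{CS}. That form is well understood combinatorially. It follows from the polynomial Hales--Jewett theorem \cite{BL99}, for which Walters \cite{Wa} gave a combinatorial proof and Shelah \cite{Sh} gave primitive recursive bounds.

The density form has resisted such treatment. Gowers \cite{Go01} raised the problem of making it quantitative. Bounds have been obtained for special families: in $\Z$, for instance, for a single square \cite{Sa}, for monomials of one degree \cite{Pr} and for polynomials of distinct degrees \cite{Pe}; and in $\Z^2$, for certain three-point configurations \cite{PPS,KKL}. For the general theorem we know of no published bound. Frantzikinakis and Sclosa \cite{FS} recorded in October 2026 that, in spite of substantial efforts, no proof of it avoiding ergodic theory was known.

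This paper gives such a proof, together with a bound.

\subsection{Main results}\
\medskip

For an increasing function $f\colon\N\to\N$ with $f(N)\ge2N$, let $f^{(i)}$ be its $i$-th iterate, and put
$$f^*(N)=f^{(N)}(N),\qquad f^{[0]}=f,\qquad f^{[j+1]}=(f^{[j]})^*.$$
Define
$$\A_0(N)=2N,\qquad \A_{p+1}(N)=\A_p^{[N]}(N).$$
The functions $\A_0^{[j]}$ are primitive recursive, and $\A_1$ is a version of the Ackermann function.

\begin{thm}\label{thm-fixed}
For all $d,k,D\in\N$ there is $j\in\N$ with the following property. Let $C\ge2$ be an integer, and let $P_1,\dots,P_k\in\Z^d[n]$ have degree at most $D$, coefficients of absolute value at most $C$, and $P_i(0)=0$. If
$$N\ge\A_{d-1}^{[j]}(C),$$
then every $E\subseteq[N]^d$ of density at least $1/C$ contains a configuration \eqref{config} with $1\le n\le N$.
\end{thm}

One more diagonalization makes the bound uniform in the length and the degree.

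\begin{thm}\label{thm-uniform}
For every $d\in\N$ there is $j\in\N$ such that the conclusion of Theorem \ref{thm-fixed} holds whenever $k,D\le C$ and $N\ge\A_d^{[j]}(C)$.
\end{thm}

The recurrence form of the theorem becomes explicit as well.

\begin{cor}\label{cor-rec}
Let $C$, $N$ and $P_1,\dots,P_k$ be as in Theorem \ref{thm-fixed} or \ref{thm-uniform}. Let $(T^v)_{v\in\Z^d}$ be a measure preserving action on a probability space $(X,\mu)$, and let $\mu(A)\ge2/C$. Then for some $n\in[N]$,
$$\mu\big(A\cap T^{-P_1(n)}A\cap\dots\cap T^{-P_k(n)}A\big)\ge\frac1{CN^{d+1}}.$$
\end{cor}

The qualitative statements are those of Bergelson and Leibman. What is new is the bound and the finite proof. The bound is very large, and for linear families and the special families above, far better ones are known. The index $j$ can be read off from the proof, but we have not computed it.

Several ingredients come from earlier work. The PET-induction is Bergelson's \cite{Be87}. Obtaining a density increment by tiling sets that are constant along a direction, using the theorem in lower dimension, goes back to Ajtai and Szemer\'edi \cite{AS} and is central in \cite{Po}. Applying a colouring theorem to a function that is almost periodic over simpler functions is the compact extension step of \cite{FK78,BL96}, which Tao \cite{Ta} made finitary for arithmetic progressions. Polynomial recurrence in modules over integral domains was proved, by ergodic theory, in \cite{BLM}.

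Two further ideas let these fit together. First, we work over a polynomial ring with infinitely many variables. There the shifts in the PET-induction can be new variables, and each resulting direction spans a submodule of rank one. Passing to the quotient lowers the dimension, so no concatenation theorem in the sense of \cite{TZ} is needed. Second, a second moment argument turns the colouring theorem into a statement about fractional tilings. Together with the induction on the dimension, this replaces the structure theory of primitive extensions.

\subsection{The organization of the paper}\
\medskip

Section \ref{s-pre} sets up the notation and the basic lemmas. Section \ref{s-state} states the theorem over the polynomial ring and deduces the results above from it. Section \ref{s-one} treats functions that are constant along one direction. Section \ref{s-pet} contains the PET-induction, and Section \ref{s-proof} completes the proof. Section \ref{s-further} describes the limits of the method.

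\section{Preliminaries}\label{s-pre}

\subsection{Rates of growth}\
\medskip

A function has \emph{level $p$} if it is at most $\A_p^{[j]}(N)$ for some $j$ and all $N\ge2$. For a function of several variables, $N$ is the largest variable. Every primitive recursive function has level $0$, and level $p$ implies level $p+1$. Functions of level $p$ are closed under composition and under $f\mapsto f^*$.

The dimension $d$ is fixed. A quantity is \emph{bounded in terms of} $C$ if it is at most a primitive recursive function of $C$. We write $N\gg C$ when $N$ is at least a suitable primitive recursive function of $C$. These functions depend only on $d$ and on the place in the argument.

\subsection{Boxes, patterns and packings}\
\medskip

Let $R=\Z[t_1,t_2,\dots]$. Let $B_N\subseteq R$ be the finite set of polynomials in $t_1,\dots,t_N$ with total degree at most $N$ and coefficients in $[-N,N]$. The \emph{size} of an element of $R$, $R^d$ or $R^d[n]$ is the least $N\ge2$ that bounds its degree in $n$ and for which $B_N$ contains all its coefficients and coordinates. Sums, products, substitutions and exact quotients have size bounded in terms of the sizes of the inputs.

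We use $\E$ for averages over finite sets. The elements of $B_C$ involve only boundedly many monomials, so large boxes are almost invariant:
\begin{equation}\label{folner}
\parbox{0.82\textwidth}{\emph{if $N\gg C$, then at most $|B_N^d|/C$ translates of $B_C^d$ meet both $B_N^d$ and its complement.}}
\end{equation}
In particular, translation by an element of $B_C^d$ changes the average over $B_N^d$ of a function with values in $[-1,1]$ by as little as we please. The same holds for $B_N$.

\begin{de}
A \emph{pattern} is a finite non-empty set $F\subseteq R^d[n]$ with $P(0)=0$ for all $P\in F$. Its size is the maximum of $|F|$ and the sizes of its members. A \emph{copy} of $F$ is a pair $(x,q)$ with $x\in R^d$ and $q\in R\setminus\{0\}$. We call $q$ its \emph{parameter} and $x+P(q)$, $P\in F$, its \emph{points}. The copy \emph{lies in} a set if all its points do.

Given weights $a(x,q)\ge0$ on copies of $F$, their \emph{load} at $y\in R^d$ is
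$$\ell(y)=\sum_{(x,q)}a(x,q)\,\#\{P\in F:\ x+P(q)=y\}.$$
The weights form a \emph{packing} of a finite set $S$ if all copies of positive weight lie in $S$ and $\ell\le1$. The \emph{deficiency} of the packing is $1-\E_S\,\ell$.
\end{de}

Tuples of real numbers carry the maximum norm $\|\cdot\|$. The \emph{oscillation} of a tuple of functions $\varphi$ on a copy is the maximum of $\|\varphi(y)-\varphi(y')\|$ over its points $y,y'$.

\subsection{Passing to a smaller box}\
\medskip

A box in $R^d$ can itself be regarded as a pattern. The next lemma does this in coordinates adapted to a given direction.

Let $c=(c',e)\in R^{d-1}\times R$ with $e\ne0$, and put $\Theta(w',w_d)=(w',0)+w_dc$. The map $\Theta$ is $R$-linear and injective. Its image contains $eR^d$, because $e(x',x_d)=\Theta(ex'-x_dc',x_d)$. Let $F$ be a pattern, and let $t$ be the first variable that occurs in neither $F$ nor $c$. Define
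$$P^\flat(n)=\Theta^{-1}\big(P(etn)/t\big),\qquad F^\flat=\{P^\flat:P\in F\}.$$
Since $P(0)=0$, the set $F^\flat$ is a pattern. It has the same cardinality and degree as $F$.

Next let $N$ be at least the sizes of $F$, $c$ and $t$, and let $S\subseteq B_N^d$ be non-empty. For $w\in\Z[t_1,\dots,t_N]^d$ put
$$Q_w(n)=\Theta\big((tw)\big|_{t=t_{N+1}n}\big),\qquad F_S=\{Q_w:w\in S\}.$$
Then $F_S$ is a pattern, and $w\mapsto Q_w$ is injective and additive. If $w$ and $\tilde w$ differ only in the last coordinate, then $Q_w-Q_{\tilde w}\in R[n]c$.

\begin{lem}\label{zoom}
Let $(x,q)$ be a copy of $F_S$. The map $w\mapsto x+Q_w(q)$ carries each copy of $F^\flat$ in $S$ with parameter in $B_N$, point by point, onto a copy of $F$. The size of the new parameter is bounded in terms of $N$ and the size of $q$.
\end{lem}

\begin{proof}
Let $\iota$ be the endomorphism of $R$ that sends $t$ to $t_{N+1}q$ and fixes the other variables. It is injective on $\Z[t_1,\dots,t_N]$, because $t_{N+1}q$ has positive degree in $t_{N+1}$. It fixes $c$ and the coefficients of $F$, and $Q_w(q)=\iota(t\,\Theta w)$. So for $0\ne s\in B_N$ and $P\in F$,
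$$Q_{w+P^\flat(s)}(q)=Q_w(q)+\iota\big(P(ets)\big)=Q_w(q)+P\big(\iota(ets)\big),$$
and $\iota(ets)\ne0$.
\end{proof}

\subsection{The colouring theorem}\
\medskip

We use Shelah's form of the polynomial Hales--Jewett theorem.

\begin{thm}[Shelah \cite{Sh}]\label{shelah}
For all $D,m,b$ there is $k$, bounded by a primitive recursive function of $D,m,b$, with the following property. Let $\Lambda$ be a set with $m$ elements, let $\mathcal U=\{u\subseteq[k]:1\le|u|\le D\}$, and colour the maps $\eta\colon\mathcal U\to\Lambda$ with $b$ colours. Then there are $w\subseteq[k]$ with $|w|\ge D$ and a choice of $\eta(u)$ for all $u\not\subseteq w$, such that all extensions of this choice in which $\eta(u)$, for $u\subseteq w$, depends only on $|u|$ have the same colour.
\end{thm}

\begin{cor}\label{vdw}
For every pattern $F$ and every $b$ there is a pattern $F'$, of size bounded in terms of $b$ and the size of $F$, with the following property. For every $b$-colouring of $F'$ there are $Q\in R^d[n]$ and an integer $a\ge1$, both of size bounded in the same way, such that the polynomials $Q(n)+P(an)$, $P\in F$, belong to $F'$ and have one colour.
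\end{cor}

\begin{proof}
Let $D\ge1$ bound the degrees in $F$. Newton's formula in the variable $a$ gives $P(an)=\sum_{s=1}^D\binom as P_s(n)$, where $P_s\in R^d[n]$ and $P_s(0)=0$. Let $\Lambda$ consist of all the $P_s$, and let $F'$ consist of all sums $\sum_{u\in\mathcal U}\eta(u)$. Colour $\eta$ by the colour of its sum, and apply Theorem \ref{shelah}. Take $a=|w|$ and $Q=\sum_{u\not\subseteq w}\eta(u)$. The extension with $\eta(u)=P_{|u|}$ for $u\subseteq w$ has sum $Q(n)+P(an)$.
\end{proof}

\subsection{Dual functions}\
\medskip

Fix non-zero $c_1,\dots,c_r\in R^d$ and $H\in\N$. In this subsection, and wherever dual functions occur, $\E_h$ is the average over $h=h'-h''$ with $h',h''$ independent and uniform in $B_H$. For $g\colon R^d\to[-1,1]$, the \emph{dual function} of \emph{order} $r$, with \emph{directions} $c_1,\dots,c_r$ and \emph{range} $H$, is
$$\D g(y)=\E_{h_1,\dots,h_r}\prod_{0\ne\omega\in\{0,1\}^r}g(y+\omega_1h_1c_1+\dots+\omega_rh_rc_r).$$
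The dual function of order $0$ is the constant $1$. A translate of a dual function is a dual function.

For $r\ge1$ let $\Phi(y)$ be the function of $h_2,\dots,h_r$ given by
$$\Phi(y)=\prod_{0\ne(\omega_2,\dots,\omega_r)\in\{0,1\}^{r-1}}g(y+\omega_2h_2c_2+\dots+\omega_rh_rc_r),$$
and define the \emph{kernel} $K(y,y')=\E_{h_2,\dots,h_r}\Phi(y)\Phi(y')$. Separating the factors with $\omega_1=0$ from those with $\omega_1=1$ gives
\begin{equation}\label{kernel}
\D g(y)=\E_h\,g(y+hc_1)\,K(y,y+hc_1).
\end{equation}
For fixed $v,v'$, the function $z\mapsto K(z+v,z+v')$ is the dual function of $z\mapsto g(z+v)g(z+v')$ with directions $c_2,\dots,c_r$ and range $H$.

\begin{lem}\label{net}
For $\ep>0$ there is $b(\ep)$, bounded in terms of $\lceil1/\ep\rceil$, with the following property. For any kernel $K$ and any points $y_1,\dots,y_J$, one can colour $R^d$ with $b(\ep)$ colours so that points $y,y'$ of the same colour satisfy
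$$\frac1J\sum_{j=1}^J|K(y,y_j)-K(y',y_j)|^2\le\ep^2 .$$
\end{lem}

\begin{proof}
Give $\mathbb R^J$ the normalized Euclidean norm. The map $V\xi=(\langle\xi,\Phi(y_j)\rangle)_{j\le J}$ has Hilbert--Schmidt norm at most $1$, so at most $16/\ep^2$ of its singular values exceed $\ep/4$. As $\Phi(y)$ has norm at most $1$, the vector $V\Phi(y)=(K(y,y_j))_j$ is within $\ep/4$ of the unit ball of a fixed subspace of dimension at most $16/\ep^2$. Cut this ball into pieces of diameter at most $\ep/2$.
\end{proof}

\section{Statements of main results}\label{s-state}

\subsection{Main results}\
\medskip

We prove the following by induction on $d$.

\begin{thm}\label{main}
Let $d\ge0$. For every pattern $F\subseteq R^d[n]$ of size at most $C$ there is $N$ such that every subset of $B_N^d$ of density at least $1/C$ contains a copy of $F$ with parameter in $B_N$. The number $N$ is at most a function of $C$ of level $d$. If $d\ge1$ and the cardinality and degree of $F$ are fixed, it is at most a function of $C$ of level $d-1$.
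\end{thm}

For $d=0$ the space $R^0$ is a point, and the parameter $1$ works. The heart of the inductive step is that a box can be packed by copies on which given dual functions are nearly constant.

\begin{prop}\label{pack}
Let $d\ge1$, and assume Theorem \ref{main} in dimension $d-1$. There is $j=j(d)$ such that the functions $T_r=\A_{d-1}^{[j+2r]}$, $r\ge0$, have the following property.

Let the pattern $F$ and the directions $c_1,\dots,c_r$ have size at most $C$, and let $H,N\ge T_r(C)$. Let $\varphi$ be a tuple of at most $C$ dual functions with these directions and range $H$. Then every translate of $B_N^d$ has a packing by copies of $F$, with parameters in $B_{T_r(C)}$ and deficiency at most $1/C$, such that $\varphi$ has oscillation at most $1/C$ on each copy.
\end{prop}

\subsection{Corollaries}\
\medskip

\begin{proof}[Proof of Theorems \ref{thm-fixed} and \ref{thm-uniform}]
Apply Theorem \ref{main} to the pattern $\{0,P_1(n^2),\dots,P_k(n^2)\}$ and the density $1/(2C)$. Call the resulting box $B_M^d$. Let $\chi\colon R\to\Z$ be a ring homomorphism with $\chi(t_i)=(2M+1)^{(M+1)^{i-1}}$ for $i\le M$. It sends the monomials occurring in $B_M$ to distinct powers of $2M+1$, so $\chi(q)\ne0$ for $0\ne q\in B_M$.

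Let $N\gg M,C$, and let $E\subseteq[N]^d$ have density at least $1/C$. Averaging over $x\in[N]^d$, we find $x$ such that $\{w\in B_M^d:x+\chi(w)\in E\}$ has density at least $1/(2C)$. A copy with parameter $q$ in this set gives \eqref{config} with $n=\chi(q)^2\in[N]$. The condition on $N$ has the same level as the bound on $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-rec}]
For $\xi$ in a subset of $X$ of measure at least $1/C$, the set $\{v\in[N]^d:T^v\xi\in A\}$ has density at least $1/C$, and so contains a configuration \eqref{config} with $n\in[N]$. There are at most $N^{d+1}$ pairs $(x,n)$. One of them therefore serves a set of $\xi$ of measure at least $1/(CN^{d+1})$. Translate by $x$.
\end{proof}

\section{The case of one invariant direction}\label{s-one}

This section contains the only use of the theorem in lower dimension. Fix a non-zero $c\in R^d$. The \emph{rows} of a pattern are its classes under the relation $Q-Q'\in R[n]c$. A tuple $\varphi$ is \emph{$C$-flat} on a copy $(x,q)$ if
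$$\|\varphi(x+Q(q))-\varphi(x+Q'(q))\|\le\frac1{3C}$$
whenever $Q$ and $Q'$ lie in the same row.

\begin{lem}\label{flat}
Assume Theorem \ref{main} in dimension $d-1$. Let $F$ and $c$ have size at most $C$. There is a pattern $F_1$, whose size is at most a function of $C$ of level $d-1$, with the following property.

Suppose that $\varphi\colon R^d\to[-1,1]^C$ is $C$-flat on a copy $(x,q)$ of $F_1$. Then there are weights on copies of $F$ such that:
\begin{enumerate}
\item $\varphi$ has oscillation at most $1/C$ on each copy of positive weight;
\item the load is at most that of $(x,q)$ with weight $1$, and its sum is at least $(1-\frac1{2C})|F_1|$;
\item the sizes of the parameters are bounded in terms of the sizes of $F_1$ and $q$.
\end{enumerate}
\end{lem}

\begin{proof}
After permuting coordinates, the last coordinate of $c$ is non-zero. Form $F^\flat$, and write $\bar P$ for the first $d-1$ coordinates of $P^\flat$. Put $b=(6C)^C$. Theorem \ref{main}, for the pattern $\{\bar P:P\in F\}$ and the density $1/(4Cb)$, gives a box $B_{N_1}^{d-1}$. Take $N_2\gg N_1,C$, and let
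$$S=B_{N_1}^{d-1}\times B_{N_2},\qquad F_1=F_S .$$

Cut $[-1,1]^C$ into $b$ cubes of side $1/(3C)$. Colour $w'\in B_{N_1}^{d-1}$ by the cube containing $\varphi(x+Q_{(w',0)}(q))$. Consider the pairs $(w',s)$, with $0\ne s\in B_{N_1}$, for which the points $w'+\bar P(s)$, $P\in F$, lie in $B_{N_1}^{d-1}$ and have one colour. Among all weights on these pairs with load at most $1$, the load being counted over $P\in F$, choose weights of maximal total load.

The points of one colour with load less than $1$ contain no such configuration, since otherwise its weight could be increased. So all the points with load less than $1$ together have density at most $1/(4C)$.

Give the weight of $(w',s)$ to every copy $((w',w_d),s)$ of $F^\flat$ that lies in $S$. The load at $(y',y_d)$ is at most the previous load at $y'$, with equality unless $y_d$ is near the boundary of $B_{N_2}$. By \eqref{folner} we obtain a packing of $S$ with deficiency at most $1/(2C)$.

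Lemma \ref{zoom} carries this packing to weights on copies of $F$ that satisfy (2) and (3). By flatness, $\varphi(x+Q_{(y',y_d)}(q))$ is within $1/(3C)$ of $\varphi(x+Q_{(y',0)}(q))$. On each of our copies the latter values lie in one cube. This gives (1).
\end{proof}

\section{The PET-induction and an example}\label{s-pet}

\subsection{An example}\
\medskip

Take $d=1$ and $F=\{0,n^2\}$. If $\E_{x,q}f_0(x)f(x+q^2)$ is not small, then by Cauchy--Schwarz neither is $\E_{x,q}f(x)f(x+2uq+u^2)$ for a suitable shift $u$. We can take $u$ to be a difference of two new variables. It follows that $f$ correlates with a dual function with direction $2u$, that is, with a function almost constant along the cosets of the ideal $2uR$. Since $P(2us)\in2uR$ for every $P\in F$, this ideal contains copies of the whole pattern. Lemma \ref{flat} is the general form of this remark.

\subsection{The general estimate}\
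\medskip

\begin{lem}\label{pet}
For all $k,D$ there is $L=L(k,D)$, of level $1$ as a function of $k+D$, and for every $\delta>0$ there is $\eta>0$, with $\lceil1/\eta\rceil$ bounded in terms of $L$ and $\lceil1/\delta\rceil$, such that the following holds.

Let $F$ have at most $k$ members, degree at most $D$ and size at most $C$. Let $H\in\N$ and $N\gg H,C,L,\lceil1/\delta\rceil$. Suppose that $E\subseteq S=B_N^d$ has density $\alpha\ge\delta$ and contains no copy of $F$ with parameter in $B_N$. Put $f=1_E-\alpha1_S$. Then
$$\E_S\,f\cdot\D f\ge\eta,$$
where $\D f$ has range $H$, has order between $1$ and $L$, and has directions whose sizes are bounded in terms of $C$, $L$ and $\lceil1/\delta\rceil$.
\end{lem}

\begin{proof}
Clearly $|F|\ge2$. Choose $N_1$ with $N\gg N_1\gg H,C,L,\lceil1/\delta\rceil$. The variable $x$ will range over $S$, and $q$ over $B_{N_1}$. All translations of $x$ and $q$ below are of size bounded in terms of the preceding parameters. By \eqref{folner} their effect is negligible compared with $\eta$, and we absorb it in the constants.

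\smallskip
\noindent{\bf Step 1.} \emph{An average containing $f$.}
For $G\subseteq F$ put $\Lambda(G)=\E_{x,q}\prod_{P\in G}1_E(x+P(q))$. Only $q=0$ contributes to $\Lambda(F)$, so $\Lambda(F)$ is negligible, whereas $\Lambda(G)$ is essentially $\alpha$ when $|G|=1$. Remove the members of $F$ one at a time. At each stage fix some $P_0\in G$, and remove a member $P$ for which $P-P_0$ has the largest degree. By telescoping, at some stage
$$|\Lambda(G)-\alpha\Lambda(G\setminus\{P\})|\ge\delta^k/(2k).$$
After translating $x$ by $-P_0(q)$, we have an inequality
\begin{equation}\label{system}
\Big|\E_{x,q}\prod_{i=0}^mf_i(x+Q_i(q))\Big|\ge\beta,
\end{equation}
with $\beta=\delta^k/(4k)$, in which:
\begin{itemize}
\item $Q_0=0$, and $Q_i-Q_{i'}$ is non-constant for $i\ne i'$;
\item all $f_i$ take values in $[-1,1]$;
\item for some $p\ge1$, the polynomial $Q_p$ has maximal degree and $f_p$ is a translate of $f$.
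\end{itemize}

\smallskip
\noindent{\bf Step 2.} \emph{Reduction to linear polynomials.}
Suppose that $\deg Q_p\ge2$. Choose $i_0\ge1$ with $Q_{i_0}$ of least degree. If $Q_1,\dots,Q_m$ all have the same degree, choose it with leading coefficient different from that of $Q_p$, when this is possible.

Let $u_1,\dots,u_J$ be the first $J=\lceil4/\beta^2\rceil$ variables not used so far. Replace $q$ by $q+u_j$, average over $j$, and apply Cauchy--Schwarz in $(x,q)$ to remove $f_0$. The diagonal terms contribute at most $1/J$. So for some $u=u_j-u_{j'}$ with $j\ne j'$ we obtain \eqref{system}, with $\beta^2/2$ in place of $\beta$, for the polynomials
$$Q_i(n)-Q_{i_0}(n),\qquad Q_i(n+u)-Q_{i_0}(n)\qquad(1\le i\le m),$$
both carrying the function $f_i$. Merge the polynomials that differ by constants, multiplying the corresponding translates of the functions. The polynomial $Q_{i_0}-Q_{i_0}$ is the new $Q_0$.

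As the new distinguished polynomial take $Q_p(n+u)-Q_{i_0}(n)$. It is not merged with any other. Indeed $Q_p(n+u)-Q_p(n)$ is non-constant because $\deg Q_p\ge2$, and for $i\ne p$ both $Q_p(n+u)-Q_i(n)$ and $Q_p(n+u)-Q_i(n+u)$ are non-constant, as one sees by setting $u_j=u_{j'}$. It also has maximal degree. Its degree is $\deg Q_p$, unless $Q_1,\dots,Q_m$ all have the same leading term. In that case all the new polynomials have degree at most $\deg Q_p-1$, and this value is attained by ours since $u$ is transcendental over the old coefficients.

Let $w_s$ be the number of distinct leading coefficients among the polynomials of degree $s$. If $\deg Q_{i_0}=s$, then the operation lowers $w_s$ by one and leaves $w_{s'}$ unchanged for $s'>s$. It at most doubles the number of polynomials. So the process ends with linear polynomials.

To bound its length, note that all polynomials of degree at most $s$ disappear after $w_s$ operations in degree $s$, each of them preceded and followed by the elimination of the lower degrees. By induction on $s$, the number of operations and the final number of polynomials are at most $\A_0^{[O(D)]}(k+2)$. Call this bound $L$. It has level $1$ in $k+D$.

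\smallskip
\noindent{\bf Step 3.} \emph{The linear case.}
Translate $x$ so that the distinguished polynomial is $0$ and carries $f$ itself, and absorb the constant terms in the functions. Then
$$\Big|\E_{x,q}\,f(x)\prod_{l=1}^rf_l(x+qc_l)\Big|\ge\beta,$$
where $1\le r\le L$, the $c_l$ are non-zero, and $\beta$ is now the final constant from Step 2, reduced to absorb the errors. Replace $(x,q)$ by $(x-\sum_lh_lc_l,\ q+\sum_lh_l)$, and average over $h_1,\dots,h_r\in B_H$. The factor $f_l$ does not depend on $h_l$. Applying Cauchy--Schwarz once in each $h_l$ gives
$$\E_x\,\E_{h_l^0,h_l^1\in B_H}\prod_{\omega\in\{0,1\}^r}f\Big(x-\sum_lh_l^{\omega_l}c_l\Big)\ge\tfrac12\beta^{2^r}.$$
After translating $x$ by $\sum_lh_l^0c_l$, the left side is $\E_Sf\cdot\D f$. Take $\eta=\frac14\beta^{2^L}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s-proof}

Let $d\ge1$, and assume Theorem \ref{main} in dimension $d-1$.

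\subsection{Proof of Proposition \ref{pack}}\
\medskip

Choose $j$ so that $T_0=\A_{d-1}^{[j]}$ satisfies $T_0(C)\ge3C$ and dominates the finitely many functions of level $d-1$ that occur below. None of these depends on $r$. Translates of dual functions are dual functions, so we may take the box to be $S=B_N^d$.

We use induction on $r$. For $r=0$ the tuple $\varphi$ is constant. Give weight $1/|F|$ to every copy $(x,1)$ that lies in $S$.

Let $r\ge1$. Write $\varphi=(\D g_1,\dots,\D g_C)$, repeating entries if necessary, and let $K_1,\dots,K_C$ be the kernels. Put $c=c_1$ and $\ep=1/(27C)$. A \emph{lower dual} is a dual function with directions $c_2,\dots,c_r$ and range $H$.

Let $F_1$ be given by Lemma \ref{flat}. Let $F_2$ be given by Corollary \ref{vdw}, applied to $F_1$ and $b(\ep)^C$ colours, and put $\kappa=|F_1|/|F_2|$. The sizes of $F_1$ and $F_2$ are at most functions of $C$ of level $d-1$.

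A \emph{marked copy} is a copy $(x,q)$ of $F_2$ together with a pair $(Q,a)$, of the size allowed in Corollary \ref{vdw}, such that $Q(n)+P(an)\in F_2$ for all $P\in F_1$. Its \emph{marked points} $x+Q(q)+P(aq)$ form a copy $(x+Q(q),aq)$ of $F_1$. Weights on marked copies have two loads: the load $\ell$ of all points, and the load $\ell'\le\ell$ of the marked points.

\medskip
\noindent{\bf Step 1.} \emph{One layer of flat copies.}

\begin{claim}
Let $C'$ be at least $27C$ and at least the size of $F_2$. Put $\gamma=1/C'$ and $N'=T_{r-1}(C')$, and suppose that $H,N\gg N'$. Let $\psi$ be a tuple of at most $C'$ lower duals. Then there are weights on marked copies in $R^d$, with $q\in B_{N'}$, such that:
\begin{enumerate}
\item[(a)] $\ell\le1$ and $\E_S\,\ell\ge1-2\gamma$;
\item[(b)] $\psi$ has oscillation at most $5\gamma$ on each copy;
\item[(c)] if $u\colon R^d\to[0,1]$ has oscillation at most $\beta$ on each copy, then
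$$|\E_S\,\ell'u-\kappa\,\E_S\,\ell u|\le\beta+\gamma;$$
\item[(d)] after discarding weights that contribute at most $2\gamma$ to $\E_S\,\ell'$, every copy lies in $S$ and $\varphi$ is $C$-flat on its marked copy of $F_1$;
\item[(e)] for some $C''$ bounded in terms of $N'$ and some tuple $\psi'$ of at most $C''$ lower duals,
$$|\ell'(y)-\ell'(y')|\le C''\|\psi'(y)-\psi'(y')\|\qquad\text{for all }y,y'\in R^d.$$
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the claim]
Put $W=B_{N'}^d$.

\emph{Sampling.} Let $J=\lceil C|W|^2/(\ep^2\gamma)\rceil$, and choose $h_1,\dots,h_J$ independently from the distribution of $\E_h$. Call $z\in R^d$ \emph{regular} if
\begin{equation}\label{sample}
\Big|\E_h\,g_k(y_0+hc)K_k(y,y_0+hc)-\frac1J\sum_{j=1}^Jg_k(y_0+h_jc)K_k(y,y_0+h_jc)\Big|\le\ep
\end{equation}
for all $k\le C$ and all $y,y_0\in z+W$. By Chebyshev's inequality, a given $z$ fails to be regular with probability at most $C|W|^2/(J\ep^2)\le\gamma$. Fix $h_1,\dots,h_J$ so that at most $\gamma|S|$ points of $S$ are not regular.

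\emph{Local data.} Let $\sigma(z)$ be the tuple of all the values
$$\psi(z+w),\qquad K_k(z+w,\,z+w_0+h_jc)\qquad(w,w_0\in W,\ k\le C,\ j\le J).$$
Each entry is a lower dual as a function of $z$, and the number of entries is bounded in terms of $N'$. Choose a maximal set of points $z_1,\dots,z_M$ whose data are at mutual distance greater than $\gamma$. Then $M$ is bounded in terms of $N'$. Put
$$\theta_i(z)=\frac{\max(0,\,2\gamma-\|\sigma(z)-\sigma(z_i)\|)}{\sum_{i'}\max(0,\,2\gamma-\|\sigma(z)-\sigma(z_{i'})\|)}.$$
The denominator is at least $\gamma$. So $\sum_i\theta_i=1$, and each $\theta_i(z)$ is a Lipschitz function of $\sigma(z)$, with constant bounded in terms of $N'$.

\emph{Marking.} By the induction hypothesis, $z_i+W$ has a packing by copies of $F_2$, with parameters in $B_{N'}$ and deficiency at most $\gamma$, on each of which $\psi$ has oscillation at most $\gamma$. Let $(x,q)$ be one of these copies. In each row of $F_2$ fix a member $Q^0$, and put $y_0=x+Q^0(q)$. For each $k\le C$, apply Lemma \ref{net} to $K_k$ and the points $y_0+h_jc$. Colour each $Q$ in this row by the $C$ colours that $x+Q(q)$ receives. This colours $F_2$ with $b(\ep)^C$ colours. Mark a monochromatic subpattern given by Corollary \ref{vdw}.

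Let $\Pi_i$ be the resulting marked packing, translated back to $W$. The weights we want are
$$\frac1{|W|}\sum_{z\in R^d}\sum_{i=1}^M\theta_i(z)\,(z+\Pi_i).$$

\emph{Verification.} If $\ell_i$ and $\ell_i'$ are the loads of $\Pi_i$, then
$$\ell(y)=\E_{w\in W}\sum_i\theta_i(y-w)\ell_i(w),\qquad \ell'(y)=\E_{w\in W}\sum_i\theta_i(y-w)\ell_i'(w).$$
Hence $\ell\le1$, and (e) holds with $\psi'(y)=(\sigma(y-w))_{w\in W}$.

Each $z$ contributes between $1-\gamma$ and $1$ to the total load. By \eqref{folner}, at most $\gamma|S|$ of the sets $z+W$ meet both $S$ and its complement. This gives (a). It also gives (c), because on a single copy the sum of $u$ over the marked points differs from $\kappa$ times its sum over all points by at most $|F_1|\beta$. If $\theta_i(z)>0$, then $\|\sigma(z)-\sigma(z_i)\|\le2\gamma$, and (b) follows.

For (d), keep only the regular $z$ with $z+W\subseteq S$. This discards at most $2\gamma$. Take a copy in $z+\Pi_i$ with $\theta_i(z)>0$, and let $y,y'$ be marked points from one row of $F_1$. They come from one row of $F_2$. Let $y_0$ be the point of the fixed member of that row. Then $y-y_0=sc$, where the size of $s\in R$ is bounded in terms of $N'$. Since $H\gg N'$, formula \eqref{kernel} and the almost invariance of $\E_h$ show that $\D g_k(y)$ is within $\ep$ of the first average in \eqref{sample}. It is therefore within $2\ep$ of the second. The same holds for $y'$, with the same $y_0$.

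The points corresponding to $y$ and $y'$ in $z_i+W$ have the same colour. Since the data at $z$ and $z_i$ differ by at most $2\gamma$, the vectors $(K_k(y,y_0+h_jc))_j$ and $(K_k(y',y_0+h_jc))_j$ are within $\ep+4\gamma$ of each other in the normalized Euclidean norm. As $|g_k|\le1$ and $\gamma\le\ep$, we conclude that
$$|\D g_k(y)-\D g_k(y')|\le5\ep+4\gamma\le9\ep=\frac1{3C}.\qedhere$$
\end{proof}

\noindent{\bf Step 2.} \emph{Many almost independent layers.}

Put $I=(24C|F_2|)^2$ and $\beta=1/I$. Apply the claim $I$ times, with constants $C'=C_1\le C_2\le\dots\le C_I$, where $C_1\ge I$. From now on $\ell_i$ and $\ell_i'$ denote the loads produced in round $i$.

In round $i$ let $\psi$ consist of the tuples $\psi'$ from all earlier rounds. Choose $C_i$ so large that it bounds the length of $\psi$ and that, by (b) and (e), each $\ell_k'$ with $k<i$ has oscillation at most $\beta$ on the copies of round $i$. We can take
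$$C_1=T_0(C),\qquad C_{i+1}=T_0(T_{r-1}(C_i)).$$
The conditions on $H$ and $N$ in all rounds hold if $H,N\ge C_{I+1}$.

Apply (c) with $u=1$ and with $u=\ell_k'$, and use (a). For $k<i$ we get
$$|\E_S\,\ell_i'-\kappa|\le3\beta,\qquad |\E_S\,\ell_i'\ell_k'-\kappa^2|\le7\beta .$$
Therefore $\E_S(\ell_i'-\kappa)(\ell_k'-\kappa)\le13\beta$ for $k\ne i$, and
$$\E_S\Big(\frac1I\sum_{i=1}^I\ell_i'-\kappa\Big)^2\le\frac{14}I .$$

Discard weights in each round as in (d). Take the remaining marked copies of $F_1$ from all rounds, with their weights divided by $\kappa I$. They lie in $S$, the tuple $\varphi$ is $C$-flat on each of them, and their load $v$ satisfies
$$\E_S|v-1|\le\xi:=\frac6{\kappa\sqrt I}.$$
Multiply the weight of each copy by the minimum of $\min(1,1/v(y))$ over its points $y$. The load is then at most $1$, and the total load has decreased by at most $|F_1|\sum_y\max(0,v(y)-1)\le|F_1|\xi|S|$. So we have a packing of $S$ by copies of $F_1$ on which $\varphi$ is $C$-flat, with deficiency at most
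$$(|F_1|+1)\xi\le\frac{12|F_2|}{\sqrt I}=\frac1{2C}.$$

\medskip
\noindent{\bf Step 3.} \emph{Conclusion.}

Replace each copy of $F_1$ in this packing by the copies of $F$ from Lemma \ref{flat}, multiplying the weights. The result is a packing of $S$ with deficiency at most $1/C$, and $\varphi$ has oscillation at most $1/C$ on each copy. Its parameters lie in $B_{C_{I+1}}$.

It remains to bound $C_{I+1}$. Write $T=T_{r-1}\ge T_0$. Since $I\le T(C)$ and $T^*(C)\ge T(T(C))\ge2T(C)+1$, we have
$$C_{I+1}\le T^{(2I+1)}(C)\le T^*(T^*(C))\le T^{[2]}(C)=T_r(C).$$
This proves Proposition \ref{pack}.\qed

\subsection{The density increment}\
\medskip

Let $F$ have size at most $C$, with $k$ members and degree $D$. Put $\delta=1/C$. Let $L$ and $\eta$ be given by Lemma \ref{pet}, and put $I=\lceil4/\eta\rceil$. Define $F^0=F$ and $F^{i+1}=(F^i)^\flat$, using $c=(0,\dots,0,1)$. All these patterns have $k$ members and degree $D$.

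Choose $C'\ge6/\eta$, bounded in terms of $C$ and $L$, that exceeds the sizes of $F^0,\dots,F^I$ and of the directions that Lemma \ref{pet} can produce for them. We construct $M_I\le M_{I-1}\le\dots\le M_0$ so that:
\begin{quote}
every subset of $B_{M_i}^d$ of density at least $\delta+i\eta/4$ contains a copy of $F^i$ with parameter in $B_{M_i}$.
\end{quote}
For $i=I$ the statement is vacuous, and we take $M_I=C'$.

Suppose that $M_{i+1}$ has been found. Put $S'=B_{M_{i+1}}^d$, and let $G=(F^i)_{S'}$ be the pattern of Lemma \ref{zoom}. Set
$$H=T_L(T_0(M_{i+1})),\qquad M_i=T_0(H),\qquad S=B_{M_i}^d .$$
Here $T_0$ is taken large enough that $T_0(M_{i+1})$ bounds the size of $G$ and that $M_i\gg H$.

Suppose that $E\subseteq S$ has density $\alpha\ge\delta+i\eta/4$ and contains no copy of $F^i$ with parameter in $B_{M_i}$. Put $f=1_E-\alpha1_S$. Lemma \ref{pet} gives a dual function $\D f$ of range $H$ and order at most $L$ with $\E_Sf\cdot\D f\ge\eta$. Proposition \ref{pack} gives a packing of $S$ by copies of $G$, with parameters in $B_H$ and deficiency at most $\eta/6$, on each of which $\D f$ has oscillation at most $\eta/6$.

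Let $a(x,q)$ be its weights and $\ell$ its load. Put $p(x,q)=a(x,q)|G|/|S|$, so that $\sum p\le1$. Let $\bar f(x,q)$ be the average of $f$ over the points of the copy $(x,q)$. Since $|f|,|\D f|\le1$ and $\E_Sf=0$,
$$\sum p\,|\bar f|\ge\E_S\,\ell f\,\D f-\frac\eta6\ge\frac{2\eta}3,\qquad \sum p\,\bar f=\E_S\,\ell f\ge-\frac\eta6 .$$
Adding these, we get $\sum p\max(\bar f,0)\ge\eta/4$. So some copy has $\bar f(x,q)\ge\eta/4$.

The set $\{w\in S':x+Q_w(q)\in E\}$ then has density at least $\delta+(i+1)\eta/4$. It therefore contains a copy of $F^{i+1}$ with parameter in $B_{M_{i+1}}$. By Lemma \ref{zoom}, the set $E$ contains a copy of $F^i$ with parameter in $B_{M_i}$. This contradiction completes the construction.

The case $i=0$ is the assertion of Theorem \ref{main}, with $N=M_0$. Since $I\le C'$,
$$M_0\le T_L^{(3I)}(C')\le T_L^*(3C')=\A_{d-1}^{[j+2L+1]}(3C').$$
If $k$ and $D$ are fixed, then $L$ is a constant, and this bound has level $d-1$ in $C$. In general
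$$M_0\le\A_d(j+2L+1+3C').$$
Both $L$ and $C'$ are at most functions of $C$ of level $1\le d$, so this bound has level $d$. The proof of Theorem \ref{main} is complete.\qed

\section{Further discussions}\label{s-further}

Each dimension costs a diagonalization because Lemma \ref{flat} is applied to patterns that grow during the induction on $r$. For a fixed linear configuration, hypergraph regularity gives a primitive recursive bound in every dimension. We do not know whether the same is true for every fixed polynomial family when $d\ge2$.

The proof multiplies parameters by elements of the ring, so it does not keep them inside a prescribed IP-set. It therefore gives no finite form of the IP polynomial Szemer\'edi theorem of Bergelson and McCutcheon \cite{BM}, and it does not address the density polynomial Hales--Jewett conjecture \cite{Be96}.

The hypothesis $P(0)=0$ is also essential to the method. One might hope to weaken it, as in \cite{BLL}, to the existence of common roots modulo every ideal of finite index. Over polynomial rings this fails even for colourings. For $z\in\Z[t]$ put
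$$q=t+t(t-1)z,\qquad u=q(q-1),\qquad v=q^2(q-1).$$
Every ideal of finite index contains $u$ and $v$ for some $z$: take $q=t^m$, where $m\ge1$ and $t^m$ is idempotent modulo the ideal. For $(x,y)\in\Z[t]^2$ let
$$\Psi(x,y)=30\int_0^1y\,\frac{dx}{dt}\,dt \pmod 1,$$
and colour $(x,y)$ by the interval $[i/8,(i+1)/8)$ that contains $\Psi(x,y)$. Since $q(0)=0$ and $q(1)=1$, for all $x,y,z$ we have
\begin{multline*}
\Psi(x+u,y+v)-\Psi(x+u,y)-\Psi(x,y+v)+\Psi(x,y)\\
=30\int_0^1s^2(s-1)(2s-1)\,ds=-\tfrac12\pmod 1 .
\end{multline*}
For four points of one colour, the left side would be within $1/4$ of $0$. So these four points never have one colour, and an effective theorem for intersective polynomials over $\Z$ would need a different argument.

\end{document}
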